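\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Ric}{\mathrm{Ric}\,}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{From random hypersurfaces to the K\"ahler-Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the normalized (twisted) K\"ahler-Ricci flow on a polarized complex manifold is the mean field limit of an explicit system of coupled Brownian motions. Each particle only sees the algebraic hypersurface passing through the other particles, and a smoothing of this hypersurface is the metric in which it diffuses. This gives a microscopic derivation of the flow, of the kind proposed by Berman and Lu, and at zero temperature it produces their moving free boundaries. When the metric is frozen the limit is instead the Wasserstein gradient flow of the K-energy. At positive temperature we prove that this flow stays smooth for all time and converges exponentially to the twisted K\"ahler-Einstein volume form.
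\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The heat equation describes the density of a large number of independent Brownian particles. The normalized twisted K\"ahler-Ricci flow
\begin{equation}\label{eq:krf}
\frac{\partial\omega(t)}{\partial t}=-\Ric\omega(t)-\beta\omega(t)+\theta,\qquad\omega(0)=\omega_0,
\end{equation}
is also a diffusion equation, but here the diffusing quantity is the geometry itself. A microscopic model of it must therefore consist of particles which create the metric that they move in. In the last section of \cite{bl}, Berman and Lu observed that the flow is formally of this type, and they proposed to derive it from Brownian motions whose metric is determined by the whole configuration. The goal of the present paper is to construct such a system and to prove that it converges.

Let $X$ be a compact connected complex manifold of dimension $n$ and $L$ an ample line bundle on $X$. We assume that $\beta\in\R$, that $\omega_0\in c_1(L)$ is K\"ahler, and that $\theta$ is a smooth closed $(1,1)$-form in $c_1(X)+\beta c_1(L)$. The flow then stays in $c_1(L)$ and exists for all time \cite{ca,tz}. The case $\theta=0$ covers canonically polarized, projective Calabi-Yau and Fano manifolds. Fix a reference K\"ahler form $\omega\in c_1(L)$ and write $\theta=\Ric\omega+\beta\omega+dd^cf$.

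Given a large integer $k$ we consider
\[
N:=\dim H^0(X,kL)
\]
particles $x_1,\dots,x_N$ on $X$. For a generic configuration there is exactly one hypersurface $D_i$ in the linear system $|kL|$ passing through all the particles except $x_i$. Write its current of integration as $[D_i]/k=\omega+dd^c\psi_i$. Let $\omega_i$ be the form obtained by running the heat equation on this current for a short time $\epsilon$, with a truncation which keeps it positive (see \eqref{eq:Geps}). The particles evolve by
\begin{equation}\label{eq:sde}
dx_i=\sqrt2\,dB_i^{\omega_i}+\nabla^{\omega_i}\Big(\beta\psi_i-f-\log\frac{\omega_i^n}{\omega^n}\Big)(x_i)\,dt,
\end{equation}
where $B_i^{\omega_i}$ is Brownian motion with respect to $\omega_i$. When $\beta\le0$ the function $\psi_i$ in the drift is smoothed as well. Set $\delta_N:=N^{-1}\sum_i\delta_{x_i}$ and $V:=\int_X\omega^n$. Our main result is the following.

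\begin{thm}\label{thm:main}
Let the particles be independent at time $0$, with law $\omega_0^n/V$, and fix $T>0$. Then
\[
\lim_{\epsilon\to0}\lim_{k\to\infty}\delta_N(t)=\frac{\omega(t)^n}{V}
\]
weakly, uniformly for $t\in[0,T]$. Moreover, for each $t\in[0,T]$,
\[
\lim_{\epsilon\to0}\lim_{k\to\infty}\frac1k[D_1(t)]=\omega(t),\qquad\lim_{\epsilon\to0}\lim_{k\to\infty}\omega_1(t)=\omega(t),
\]
in the weak topology of currents and in the $C^\infty$-topology, respectively. For small $\epsilon$ the inner limits exist in probability and are deterministic.
\end{thm}

By a diagonal argument one can also let $\epsilon=\epsilon_k$ tend to zero with $k$, sufficiently slowly. We do not obtain an explicit admissible rate.

No Monge-Amp\`ere equation is solved along the process. The coefficients in \eqref{eq:sde} are computed from the configuration by taking a determinant and smoothing, and the Calabi-Yau correspondence between volume forms and K\"ahler metrics only appears in the limit. Since $\omega_i$ does not depend on $x_i$, the process is reversible when $\beta>0$. For $L=K_X$, $\beta=1$ and $\theta=0$ its equilibrium measure is, for every $\epsilon$, Berman's canonical point process \cite{b1}, from which the K\"ahler-Einstein metric emerges. Thus the K\"ahler-Ricci flow describes the relaxation of that point process towards equilibrium.

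\subsubsection*{The zero-temperature limit and moving free boundaries}

The main theme of \cite{bl} is the limit $\beta\to\infty$ of the flow. Combining it with Theorem \ref{thm:main} shows that, as the temperature tends to zero, the particles are confined to a shrinking droplet, which is the coincidence set of a plurisubharmonic envelope (Corollary \ref{cor:zero}).

\subsubsection*{Frozen metrics and the Wasserstein gradient flow of the K-energy}

Suppose that all the metrics $\omega_i$ in \eqref{eq:sde} are replaced by $\omega$. One then obtains the Langevin dynamics of the Slater determinant, in which there is no smoothing. Its expected limit \cite{bo}, \cite[Conjecture 7.7]{b2} is
\begin{equation}\label{eq:wass}
\frac{\partial\rho}{\partial t}=\Delta\rho-\dv\big(\rho\nabla(\beta\varphi-f)\big),\qquad(\omega+dd^c\varphi)^n=\rho\,\omega^n.
\end{equation}
This is the gradient flow of the twisted K-energy for the Wasserstein metric. In contrast to \eqref{eq:krf} it is non-local, and we are not aware of any previous global regularity result for it when $n>1$.

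\begin{thm}\label{thm:wass}
Assume that $\beta>0$ and let $\rho_0$ be a smooth positive probability density with respect to $dV:=\omega^n/V$. Then \eqref{eq:wass} has a smooth positive solution $\rho_t$ for all $t\ge0$. The measure $\rho_tdV$ converges exponentially fast, in relative entropy, to the normalized volume form of the K\"ahler metric solving $\Ric\omega_*=-\beta\omega_*+\theta$. If the particles in the frozen system are initially independent with law $\rho_0dV$, then $\delta_N(t)\to\rho_tdV$ in probability, uniformly on bounded time intervals.
\end{thm}

\subsection{Further relations to previous results}

The equilibrium theory is due to Berman \cite{b1}. Its dynamic counterpart was established by Berman and \"Onnheim \cite{bo} in the real (toric) setting, with a fixed background metric. Their proof rests on a convexity property of the interaction which is not available in the complex setting, as pointed out in \cite{b2}. The gradient flow structure of the K\"ahler-Ricci flow which motivates \eqref{eq:sde} comes from \cite{cz,bl}. A deterministic algebraic approximation of the flow by Bergman kernels was given in \cite{b3}. Brownian motion along a given Ricci flow is studied in \cite{co}, and a stochastic target representation of the Ricci flow on surfaces in \cite{np}. These two works do not concern many particle limits.

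Our overall scheme is the one used by Fournier, Hauray and Mischler for point vortices \cite{fhm}. It consists of bounds on the entropy and the Fisher information, followed by compactness and a uniqueness theorem. Smoothing the empirical data in order to define a diffusion coefficient is a familiar device for moderately interacting particles \cite{oe,jm}. The difficulty here is that, for $n>1$, the interaction is not a sum over pairs, so that the coefficients are not explicit functionals of $\delta_N$. We identify them by comparing two bounds on a determinant (Proposition \ref{prop:static}), using the work of Berman-Boucksom \cite{bb} and the variational approach of \cite{bbgz}. The regularity in Theorem \ref{thm:wass} is based on B\l ocki's gradient estimate \cite{blo}, used in an integrated form as in Chen-He \cite{ch}. The point is that its dependence on the right-hand side is sublinear.

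\subsection{Organization}

In Section \ref{sec:mf} we prove a mean field limit for a general rule assigning a metric to a hypersurface. In Section \ref{sec:krf} the smoothing is removed, which proves Theorem \ref{thm:main}, and the zero-temperature limit is deduced. Theorem \ref{thm:wass} is proved in Section \ref{sec:wass}. The final section lists some questions that remain open.

\section{The mean field limit of the particle system}\label{sec:mf}

\subsection{Notation and setup}

We set $dd^c:=\frac{i}{2\pi}\partial\bar\partial$, $\omega_\varphi:=\omega+dd^c\varphi$ and $\MA(\varphi):=\omega_\varphi^n/V$. For a K\"ahler form $\eta$ we write
\[
\Delta_\eta u:=\mathrm{tr}_\eta dd^cu,\qquad|\nabla u|_\eta^2:=\mathrm{tr}_\eta(du\wedge d^cu).
\]
These are the Laplacian and the squared gradient of a fixed multiple of the Riemannian metric of $\eta$, whose gradient operator is denoted by $\nabla^\eta$. The index is dropped when $\eta=\omega$. Divergences, norms and integrals are taken with respect to $dV=\MA(0)$ unless another measure is indicated. Thus
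\begin{equation}\label{eq:div}
\dv\nabla^\eta u=\Delta_\eta u+du(b_\eta),\qquad b_\eta:=\nabla^\eta\log(\omega^n/\eta^n).
\end{equation}
We denote by $Q_\delta:=e^{\delta\Delta}$ the heat semigroup. For a probability density $\rho$ on $X$ or $X^N$ we set $\Ent(\rho):=\int\rho\log\rho$ and $I(\rho):=\int|\nabla\rho|^2/\rho$.

Let $\cH$ be the space of smooth $\varphi$ with $\omega_\varphi>0$, and let $\X$ be the space of $\omega$-psh functions with $\int\psi=0$. The Aubin-Mabuchi energy, i.e.\ the primitive of $\MA$ vanishing at $0$, is denoted by $\cE$.

\subsubsection{The particle system}

Fix a metric $\|\cdot\|$ on $L$ with curvature $\omega$ and an $L^2$-orthonormal basis $s_1,\dots,s_N$ of $H^0(X,kL)$. Set
\[
\Psi(x_1,\dots,x_N):=\frac1k\log\|\det(s_a(x_b))\|^2,\qquad U_N:=\{\Psi>-\infty\}\subset X^N.
\]
On $U_N$ the function $\psi_i\in\X$ is, up to an additive constant, $\Psi$ viewed as a function of its $i$th variable. It depends continuously on the points $x_j$, $j\ne i$, and not on $x_i$.

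A \emph{metric rule} is a map $\G$ from $\X$ to the space of K\"ahler forms which is Lipschitz from $L^1$ to $C^j$ for every $j$. Since $\X$ is compact, the forms $\G(\psi)$ are bounded in $C^\infty$ and uniformly equivalent to $\omega$. The frozen system corresponds to $\G\equiv\omega$. The rule in Theorem \ref{thm:main} is, for $0<\epsilon<1$,
\begin{equation}\label{eq:Geps}
\G_\epsilon(\psi):=\omega+c\,dd^cQ_\epsilon\psi,
\end{equation}
where $c=c(\psi)$ is the largest number in $]0,1]$ such that the right-hand side is $\ge\epsilon\omega$. The potential of the drift is
\[
\V(\psi):=\beta\psi-f\quad(\beta>0),\qquad\V(\psi):=\beta Q_\epsilon\psi-f\quad(\beta\le0).
\]
With $\omega_i:=\G(\psi_i)$ and $v_i:=\V(\psi_i)$, the particle system is the diffusion on $U_N$ with generator
\begin{equation}\label{eq:gen}
\cL F:=\sum_{i=1}^N\Big(\dv_i\nabla_i^{\omega_i}F+\langle\nabla v_i,\nabla_iF\rangle_{\omega_i}\Big).
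\end{equation}
By \eqref{eq:div} this is the meaning of \eqref{eq:sde}. For $\beta>0$ the operator $\cL$ is symmetric with respect to the Gibbs measure $e^{\beta\Psi-\sum f(x_i)}dV^{\otimes N}$.

\subsection{Statement of the main result}

The macroscopic equation attached to $\G$ is
\begin{equation}\label{eq:mf}
\frac{\partial\rho}{\partial t}=\dv\big(\nabla^\eta\rho-\rho\nabla^\eta v\big),\qquad\eta=\G(\varphi),\quad v=\V(\varphi),\quad\MA(\varphi)=\rho\,dV,
\end{equation}
with $\varphi\in\X$. A solution on $[0,T]$ is called \emph{classical} if $\rho$ and $\varphi$ are continuous curves in $C^3(X)$, with $\rho>0$ and $\omega_\varphi>0$.

\begin{thm}\label{thm:mf}
Let $\G$ be a metric rule and $(\sigma_t,\varphi_t)$ a classical solution of \eqref{eq:mf} on $[0,T]$, with $\sigma_0$ smooth. Let the particles be initially independent with law $\sigma_0dV$. Then, as $k\to\infty$, $\delta_N(t)\to\sigma_tdV$ weakly and uniformly on $[0,T]$, in probability. Moreover, $\psi_1(t)\to\varphi_t$ in $L^1$, in probability, for each $t\in[0,T]$.
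\end{thm}

In the rest of this section the constants may depend on $\G$, $\V$, $\sigma$ and $T$, but never on $k$.

\subsection{Preliminaries}

\subsubsection{Pluripotential theory}

We will use the following known facts.

\smallskip
(P1) The space $\X$ is compact, and on it the topologies of $L^p$ ($p<\infty$) and $W^{1,1}$ coincide. For continuous $u$ the function $\psi\mapsto\sup(\psi-u)$ is continuous on $\X$. Every $\omega$-psh function is a decreasing limit of elements of $\cH$, and $\cE$ is continuous along such sequences; see \cite{gz}. In particular
\[
\varpi(\delta):=\sup_{\psi\in\X}\|\psi-Q_\delta\psi\|_{W^{1,1}}\to0\quad\text{as }\delta\to0.
\]
Moreover, $Q_\delta\psi\ge\psi-n\delta$, since $\Delta\psi\ge-n$.

\smallskip
(P2) If a probability measure $\mu$ has finite entropy, then $\X\subset L^1(\mu)$ and the functional $\cE(\psi)-\int\psi\,d\mu$ has a unique maximizer $\varphi[\mu]$ in $\X$. It is the unique finite energy solution in $\X$ of $\MA(\varphi)=\mu$. The maximum $E(\mu)$ is also the supremum over $\cH$. The map $\mu\mapsto\varphi[\mu]$ is continuous on each sublevel set of the entropy \cite{bbgz,bbegz}. If the densities are bounded in $L^2$, then the potentials are bounded in a H\"older space \cite{ko}, and hence the map is continuous into $C^0(X)$.

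\smallskip
(P3) For $u\in\cH$ consider the Hermitian form $H_u(s):=\int\|s\|^2e^{-ku}$ on $H^0(X,kL)$. By the sub-mean value inequality, $\|s\|^2\le C_uk^ne^{ku}H_u(s)$. By \cite{bb}, for $u,w\in\cH$,
\[
\lim_{k\to\infty}\frac1{Nk}\log\frac{\det H_w}{\det H_u}=\cE(u)-\cE(w).
\]

\subsubsection{Some inequalities}

Let $m$ be a probability measure on $X$, $0\le u\le M$ and $\lambda>0$. The entropy inequality $\lambda\int u\,dm\le\Ent(m)+\log\int e^{\lambda u}$ gives
\begin{equation}\label{eq:entineq}
\int u\,dm\le\frac{\Ent(m)}{\lambda}+e^{\lambda M}\|u\|_{L^1}.
\end{equation}

\begin{lem}\label{lem:form}
If $|u|\le\delta$ and $\Delta u\ge-A$ with $A\geq0$, then for all $q\in W^{1,2}$
\[
\int q^2|\nabla u|^2\le16\delta^2\int|\nabla q|^2+4A\delta\int q^2.
\]
\end{lem}

\begin{proof}
By heat regularization and Fatou's lemma we may assume that $u$ and $q$ are smooth. Then
\[
\int q^2|\nabla u|^2=-\int(u+\delta)\big(q^2\Delta u+2q\langle\nabla q,\nabla u\rangle\big)\le2A\delta\int q^2+4\delta\int|q||\nabla q||\nabla u|.
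\]
The last term is at most $\frac12\int q^2|\nabla u|^2+8\delta^2\int|\nabla q|^2$.
\end{proof}

\begin{lem}\label{lem:onesided}
For each $\delta>0$ there is a constant $C_\delta$ such that
\[
\int\langle\nabla q^2,\nabla\psi\rangle_\eta\le\delta\int|\nabla q|^2+C_\delta\int q^2
\]
for all $\eta\in\G(\X)$, $\psi\in\X$ and $0\le q\in W^{1,2}$ with $q\nabla\psi\in L^2$.
\end{lem}

\begin{proof}
First let $q$ be bounded and $\psi$ smooth and $\omega$-psh. Since $\Delta_\eta\psi\ge-C$, formula \eqref{eq:div} bounds the left-hand side by
\[
C\int q^2+\int\psi\dv(q^2b_\eta)\le C\|q\|_2^2+C\|\psi q\|_2\big(\|q\|_2+\|\nabla q\|_2\big).
\]
By the H\"older and Sobolev inequalities, $\|\psi q\|_2\le\delta'\|\nabla q\|_2+C\|q\|_2$ for any $\delta'>0$. Here $C$ only depends on $\delta'$ and on a bound for some $L^p$-norm of $\psi$. This proves the inequality in this case. It extends to bounded $\omega$-psh functions, which are weak $W^{1,2}$-limits of their decreasing regularizations. Finally, apply it to $\min(q,j)$ and $\max(\psi,-j)$ and use dominated convergence.
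\end{proof}

We also need a standard chain rule.

\begin{lem}\label{lem:chain}
Let $\nu_t$, $t\in[0,T]$, be a weakly continuous curve of probability measures, having a density $\rho_t$ for almost all $t$ and a bounded density $\rho_0$ at $t=0$. Assume that
\[
\partial_t\rho+\dv(\rho\xi)=0,\qquad\int_0^T\!\!\int\Big(\frac{|\nabla\rho|^2}{\rho}+\rho|\xi|^2\Big)<\infty.
\]
Let $\Theta$ be a continuous, convex and superlinear function on $[0,\infty[$ such that $s\Theta''(s)$ is bounded and continuous for $s>0$. Then every $\nu_t$ has a density, and
\[
\int\Theta(\rho_t)\le\int\Theta(\rho_0)+\int_0^t\!\!\int\Theta''(\rho)\rho\,d\rho(\xi).
\]
\end{lem}

\begin{proof}
Denote also by $Q_\delta$ the Hodge heat semigroup on one-forms, identified with vector fields. It commutes with $\nabla$ and $\dv$, and $|Q_\delta W|\le e^{C\delta}Q_\delta|W|$. We have
\[
\frac{d}{dt}\int\Theta(Q_\delta\rho)=\int\Theta''(Q_\delta\rho)\langle Q_\delta\nabla\rho,Q_\delta(\rho\xi)\rangle.
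\]
By the Cauchy-Schwarz inequality the integrand is dominated by $CQ_\delta(|\nabla\rho|^2/\rho+\rho|\xi|^2)$. As $\delta\to0$ this majorant converges in $L^1$, to a function vanishing on $\{\rho=0\}$. Hence the time integral of the right-hand side converges. We conclude using Jensen's inequality at time $0$ and lower semicontinuity at time $t$.
\end{proof}

\subsection{A priori estimates}

\begin{prop}\label{prop:apriori}
The martingale problem for $\cL$ on $U_N$ is well posed, and its solution never leaves $U_N$. If the initial law is $(\sigma_0dV)^{\otimes N}$, then the law at time $t$ has a symmetric density $\rho^N_t$, and
\begin{equation}\label{eq:apriori}
\sup_{t\le T}\Ent(\rho^N_t)+\int_0^TI(\rho^N_t)\,dt+\E\int_0^T\sum_i|\nabla v_i(x_i)|^2dt\le CN.
\end{equation}
\end{prop}

\begin{proof}
\emph{Bounds on $\Psi$.} By the Gram-Schmidt process, $e^{k\Psi}=\prod_jK^{(j)}(x_j)$ on $U_N$, where $K^{(j)}$ is the Bergman function of the space of sections vanishing at $x_1,\dots,x_{j-1}$. This space is non-zero, so $1\le\sup K^{(j)}\le Ck^n$. Since $k^{-1}\log K^{(j)}$ is $\omega$-psh and does not depend on $x_j$, (P1) gives
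\begin{equation}\label{eq:Psibounds}
\Psi\le CN,\qquad\E\,\Psi\ge-CN\ \text{ at time }0.
\end{equation}

\emph{Existence.} The coefficients of $\cL$ involve derivatives of $\omega_i$ and $v_i$ only in the variable $x_i$. Hence they are continuous on $U_N$, and $\cL$ is uniformly elliptic. By \cite{sv} the martingale problem is well posed up to the exit time from $U_N$. If $\beta>0$, then \eqref{eq:div} and $\Delta_{\omega_i}\psi_i\ge-C$ give
\begin{equation}\label{eq:LPsi}
\cL\Psi\ge c\sum_i|\nabla_i\Psi|^2-CN\qquad(c>0).
\end{equation}
So $\Psi+CNt$ is a local submartingale which is bounded above on $[0,T]$, and it cannot tend to $-\infty$. It\^o's formula and \eqref{eq:Psibounds} then bound the last term of \eqref{eq:apriori}. If $\beta\le0$ that bound is trivial. In this case the submartingale argument applies to the generator $\sum_i\Delta_{\omega_i}$, which differs from $\cL$ by a bounded drift, and Girsanov's theorem shows that there is no exit. The law is symmetric by uniqueness.

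\emph{Entropy and Fisher information.} We approximate $\cL$ by generators of the form \eqref{eq:gen} with smooth coefficients on $X^N$. The form $\omega_i$ is mollified in the variables $x_j$, $j\ne i$, which preserves the K\"ahler condition and all the bounds. If $\beta\le0$ the same is done with $v_i$. If $\beta>0$ we replace $v_i$ by $\beta\chi_l(\Psi)-f$. Here $\chi_l$ is smooth, convex and increasing, equal to the identity on $[-l,\infty[$ and constant near $-\infty$. The function $\chi_l(\Psi)$ is $\omega$-psh in each variable and satisfies \eqref{eq:Psibounds}, as well as \eqref{eq:LPsi} for the approximate generator. Hence the last term in \eqref{eq:apriori} is at most $CN$ for the approximate processes too. Their densities solve
\[
\partial_t\rho=\sum_i\dv_i\big(\nabla_i^{\omega_i}\rho-\rho\nabla^{\omega_i}v_i\big),
\]
so that
\[
\frac{d}{dt}\Ent(\rho)\le-cI(\rho)+C\,\E\sum_i|\nabla v_i(x_i)|^2.
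\]
This proves \eqref{eq:apriori} for the approximations. Their coefficients converge locally uniformly on $U_N$, so their laws converge \cite[Chapter 11]{sv}. Finally, $\Ent$ and $I$ are weakly lower semicontinuous.
\end{proof}

\subsection{The hypersurfaces and the Calabi-Yau equation}

The next proposition is where the Monge-Amp\`ere operator appears. It does not involve the dynamics.

\begin{prop}\label{prop:static}
Let $\rho^N$ be probability densities on $X^N$ with $\Ent(\rho^N)\le AN$. Let $\Gamma$ be a limit point of the laws of $(\delta_N,\psi_N)$. Then, for $\Gamma$-almost every $(\mu,\psi)$, the measure $\mu$ has finite entropy and $\psi=\varphi[\mu]$.
\end{prop}

\begin{proof}
Let $F$ be a closed set of probability measures on which $\Ent>B$. By Sanov's theorem and the entropy inequality, the upper limit of the probability that $\delta_N\in F$ is at most $A/B$. Exhausting the open set $\{\Ent>B\}$ gives $\Gamma(\Ent(\mu)>B)\le A/B$. Hence $\Ent(\mu)<\infty$ almost surely.

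Fix $u,w\in\cH$ with $0\le w\le u$. For $0\le j<N$ define
\[
H^{(j)}(s):=H_u(s)+\sum_{a\le j}\|s(x_a)\|^2,\qquad K_j(x):=\sup_{s\ne0}\frac{\|s(x)\|^2}{H^{(j)}(s)},
\]
and $\phi_j:=k^{-1}\log(1+K_j)$. The function $\phi_j$ is $\omega$-psh and only depends on $x_1,\dots,x_j$. By (P3), $0\le\phi_j\le M$ for a constant $M$ depending on $u$. The formula for the determinant of a rank one perturbation gives
\[
Y:=\frac1{Nk}\log\frac{\det H^{(N-1)}}{\det H_u}=\frac1N\sum_{j=1}^{N-1}\phi_{j-1}(x_j).
\]

\emph{The upper bound on $Y$.} Since $H_u\le H_w$, the determinant of $H^{(N-1)}$ increases when $H_u$ is replaced by $H_w$. By the same rank one formula and (P3), the resulting determinant is at most $\det H_w\prod_{j<N}(1+Ck^ne^{kw(x_j)})$. As $w\ge0$, this yields
\[
Y\le\int w\,d\delta_N+\cE(u)-\cE(w)+o(1),
\]
uniformly in the configuration.

\emph{The lower bound on $Y$.} Let $\ell$ be a section with $\|\ell\|^2=e^{k\psi_N}$. It vanishes at $x_1,\dots,x_{N-1}$, and therefore $H^{(j)}(\ell)=H_u(\ell)\le e^{k\sup(\psi_N-u)}$ for all $j$. Testing $K_j$ on $\ell$ gives
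\[
\phi_j\ge\psi_N-\sup(\psi_N-u)\quad\text{on }X.
\]
Apply $Q_\delta$ to this inequality and evaluate it at $x_{j+1}$. For fixed $\delta$ we obtain
\[
Y\ge\int Q_\delta\psi_N\,d\delta_N-\sup(\psi_N-u)-R-o(1),
\]
where
\[
R:=\frac1N\sum_{j=1}^{N-1}|\phi_{j-1}-Q_\delta\phi_{j-1}|(x_j).
\]
Now apply \eqref{eq:entineq} to the conditional law of $x_j$ given $x_1,\dots,x_{j-1}$. The expected entropies of these conditional laws add up to at most $AN$. Hence
\[
\E R\le A/\lambda+e^{\lambda M}\varpi(\delta).
\]

\emph{Conclusion.} Combine the two bounds and let $k\to\infty$, using the continuity in (P1). Then use $Q_\delta\psi\ge\psi-n\delta$, and let first $\delta\to0$ and then $\lambda\to\infty$. We find that $\Gamma$-almost surely
\begin{equation}\label{eq:key}
\cE(w)-\int w\,d\mu\le\cE(u)+\sup(\psi-u)-\int\psi\,d\mu.
\end{equation}
Both sides are unchanged when constants are added to $u$ and $w$, so the restriction $0\le w\le u$ can be dropped. Both sides are also continuous in the uniform norm. By separability, \eqref{eq:key} therefore holds almost surely for all $u,w\in\cH$ simultaneously. Taking the supremum over $w$ and letting $u$ decrease to $\psi$ gives $E(\mu)\le\cE(\psi)-\int\psi\,d\mu$. By (P2) this means that $\psi=\varphi[\mu]$.
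\end{proof}

\subsection{Existence and characterization of the large $N$ limit}

By a \emph{weak solution} of \eqref{eq:mf} we mean a weakly continuous curve $\nu_t$ of probability measures, with densities $\rho_t$ for almost all $t$, such that
\begin{equation}\label{eq:weak}
\int_0^T\!\!\int\Big(\frac{|\nabla\rho|^2}{\rho}+\rho|\nabla v|^2\Big)<\infty
\end{equation}
and \eqref{eq:mf} holds in the sense of distributions with $\varphi=\varphi[\nu_t]$. This potential is defined for almost all $t$, by the logarithmic Sobolev inequality and (P2).

\begin{prop}\label{prop:limit}
The laws of the curves $\delta_N(t)$, $t\in[0,T]$, are tight. Any limit point is concentrated on weak solutions of \eqref{eq:mf} with initial value $\sigma_0dV$.
\end{prop}

\begin{proof}
For $\chi\in C^\infty(X)$ we have
\begin{equation}\label{eq:ito}
\int\chi\,d\delta_N\Big|_0^t=\int_0^t\frac1N\sum_i\Big(\dv\nabla^{\omega_i}\chi+\langle\nabla v_i,\nabla\chi\rangle_{\omega_i}\Big)(x_i)\,ds+M_t,
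\end{equation}
where $M$ is a martingale with $\E\sup_tM_t^2\le C/N$. By \eqref{eq:apriori} the integrand is bounded in $L^2(\mathbb P\otimes ds)$. This gives tightness. Pass to a subsequence and, by Skorokhod's theorem, realize the systems on one probability space so that $\delta_N\to\nu$ almost surely, uniformly in time. The initial value is $\sigma_0dV$ by the law of large numbers.

\emph{Step 1: the potentials.} Fix $t$ and choose the index $i$ uniformly at random. By \eqref{eq:apriori}, symmetry and Proposition \ref{prop:static}, the pair $(\delta_N(t),\psi_i(t))$ converges in law to $(\nu_t,\varphi[\nu_t])$. The first component converges almost surely, and the second component of the limit is a Borel function of the first. By Lusin's theorem the second component therefore converges in probability:
\begin{equation}\label{eq:psiconv}
\E\,\frac1N\sum_i\|\psi_i(t)-\varphi[\nu_t]\|_{L^1}\to0.
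\end{equation}

\emph{Step 2: the Fisher information.} We claim that $\E I(\nu_t)\le\liminf I(\rho^N_t)/N$; compare \cite{hm}. Recall that $I(\mu)=\sup_W\int(2\dv W-|W|^2)d\mu$, where $W$ runs over a countable family of smooth vector fields. Take finitely many such fields $W_a$. Let $\lambda_a$ be a partition of unity on the space of probability measures, consisting of smooth functions of finitely many integrals $\int\chi\,d\mu$. Test $\nabla_i\rho^N_t$ against $\sum_a\lambda_a(\delta_N)W_a(x_i)$. Since $\nabla_i\lambda_a(\delta_N)=O(1/N)$, we get
\[
\frac{I(\rho^N_t)}N\ge\E\sum_a\lambda_a(\delta_N)\int(2\dv W_a-|W_a|^2)\,d\delta_N-O(1/N).
\]
Letting $N\to\infty$ and optimizing over $\lambda_a$ and $W_a$ proves the claim. By Fatou's lemma the first term in \eqref{eq:weak} has finite expectation.

\emph{Step 3: the gradients.} Let $G$ be a bounded and uniformly continuous function on $\X\times T^*X$, and write $\varphi=\varphi[\nu_t]$. We claim that
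\begin{equation}\label{eq:Gconv}
\frac1N\sum_iG\big(\psi_i,d\psi_i(x_i)\big)\to\int G(\varphi,d\varphi)\,d\nu_t\quad\text{in }L^1(\mathbb P\otimes dt).
\end{equation}
Apply the logarithmic Sobolev inequality in the variable $x_i$ and use \eqref{eq:apriori}. This shows that the expected entropy of the law of $x_i$, conditioned on all the other particles, has a bounded time integral. Now $\psi_i$ is a function of the other particles. Hence \eqref{eq:entineq} gives
\[
\int_0^T\E\min\big\{1,|d(\psi_i-Q_\delta\psi_i)(x_i)|\big\}\,dt\le C/\lambda+Te^\lambda\varpi(\delta).
\]
So $d\psi_i$ may be replaced by $dQ_\delta\psi_i$ in \eqref{eq:Gconv}, with an error tending to zero with $\delta$, uniformly in $N$. After this replacement the summand is a continuous function of $(\psi_i,x_i)$. By \eqref{eq:psiconv} the average then converges to $\int G(\varphi,dQ_\delta\varphi)d\nu_t$. Since $\nu_t$ is absolutely continuous, letting $\delta\to0$ proves the claim.

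\emph{Step 4: the equation.} If $\beta\le0$, then \eqref{eq:psiconv} already suffices to pass to the limit in \eqref{eq:ito}, and $\nabla v$ is bounded. If $\beta>0$, apply \eqref{eq:Gconv} to $G(\psi,\zeta)=\min(|\zeta|^2,B)$ and let $B\to\infty$. By \eqref{eq:apriori} the second term in \eqref{eq:weak} has finite expectation. Next, truncate $d\psi_i$ and $d\varphi$ at length $B$. By the $L^2$-bounds this changes the integrand of \eqref{eq:ito}, and its expected limit, by $O(1/B)$ in $L^1(\mathbb P\otimes dt)$. The truncated integrand converges by \eqref{eq:Gconv}. Hence, almost surely,
\[
\int\chi\,d\nu\Big|_0^t=\int_0^t\!\!\int\big(\dv\nabla^\eta\chi+\langle\nabla v,\nabla\chi\rangle_\eta\big)\,d\nu_s\,ds
\]
for a countable dense set of $\chi$ and $t$, and so for all of them.
\end{proof}

\begin{prop}\label{prop:unique}
A weak solution of \eqref{eq:mf} with the same initial value as a classical solution coincides with it.
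\end{prop}

\begin{proof}
Write $(\rho,\eta,v)$ for the weak solution and $(\sigma,\bar\eta,\bar v)$ for the classical one, whose potential is $\varphi$. The corresponding velocities are $\xi=\nabla^\eta(v-\log\rho)$ and $\bar\xi=\nabla^{\bar\eta}(\bar v-\log\sigma)$.

\emph{Step 1: $\rho_t$ is bounded in $L^2$.} Given $B>0$, define $\Theta$ by $\Theta(0)=\Theta'(0)=0$ and $\Theta''(s)=\min(1,B/s)$. Let $p(s):=\int_0^s\min(r,B)dr$ and $q:=\sqrt{p(\rho)}$. One checks directly that
\[
q^2\le\min\{\Theta(\rho),B\rho\},\qquad|\nabla q|^2\le\tfrac12\Theta''(\rho)|\nabla\rho|^2.
\]
The integrand in Lemma \ref{lem:chain} is $-\Theta''(\rho)|\nabla\rho|^2_\eta+\langle\nabla q^2,\nabla v\rangle_\eta$. Its integral over $X$ is at most $C\int\Theta(\rho)$, with $C$ independent of $B$. Indeed, for the part of $v$ which is bounded in $C^2$ this follows by integrating by parts. For the singular part, present when $\beta>0$, it follows from Lemma \ref{lem:onesided} and \eqref{eq:weak}. Gronwall's lemma bounds $\int\Theta(\rho_t)$ independently of $B$, and we let $B\to\infty$.

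By (P2) the function $u_t:=\varphi[\rho_tdV]-\varphi_t$ is now continuous on $X\times[0,T]$. It is enough to show that if $\rho=\sigma$ at a time $t_0$, then the same holds shortly afterwards. We may thus assume that $\|u_t\|_\infty\le\delta\le1$, with $\delta$ as small as we like.

\emph{Step 2: the potential is controlled by the relative entropy.} Set
\[
h:=\rho/\sigma,\qquad H:=\int\rho\log h,\qquad J:=\int|\nabla\sqrt h|^2.
\]
Then $\int(\sqrt h-1)^2\sigma\le H$. Integrating by parts,
\[
V\int u(\sigma-\rho)=\sum_{j=0}^{n-1}\int_Xdu\wedge d^cu\wedge\omega_\varphi^{\,j}\wedge\omega_{\varphi+u}^{\,n-1-j}\ge c\int|\nabla u|^2,
\]
where we only kept the term $j=n-1$. Writing $h-1=(\sqrt h-1)\big(2+(\sqrt h-1)\big)$ shows that the left-hand side is at most $C\sqrt H(\|u\|_2+\sqrt H)$. Since $\int u=0$, the Poincar\'e inequality gives $\int|\nabla u|^2\le CH$. Next, $\Delta u\ge-C$ and $h\le2+2(\sqrt h-1)^2$. Hence Lemma \ref{lem:form}, applied to $q=\sqrt h-1$, yields
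\begin{equation}\label{eq:gradu}
\int(1+h)|\nabla u|^2\le CH+C\delta^2J.
\end{equation}

\emph{Step 3: Gronwall's lemma.} Apply Lemma \ref{lem:chain} with $\Theta(s)=s\log s$, and test the equation against $\log\sigma$. This gives
\[
H(t)\le\int_{t_0}^t\!\!\int\rho\,d\log h\,(\xi-\bar\xi).
\]
We have
\[
\xi-\bar\xi=-\nabla^\eta\log h+\nabla^\eta(v-\bar v)+(\nabla^\eta-\nabla^{\bar\eta})(\bar v-\log\sigma).
\]
The last term is bounded by $C\|u\|_1$, since $\G$ is Lipschitz. The middle term is bounded by $C|\nabla u|$ if $\beta>0$, and by $C\|u\|_1$ otherwise. So the inner integral is at most
\[
-cJ+C\int(1+h)|\nabla u|^2.
\]
By \eqref{eq:gradu} this is at most $CH$ when $\delta$ is small enough. Hence $H=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mf}]
By Propositions \ref{prop:limit} and \ref{prop:unique}, the curves $\delta_N$ converge in law to the deterministic curve $\sigma_tdV$, and hence in probability. The convergence of $\psi_1(t)$ then follows from Proposition \ref{prop:static} and symmetry.
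\end{proof}

\section{Convergence towards the K\"ahler-Ricci flow}\label{sec:krf}

\subsection{Removing the smoothing}

Write $\omega(t)=\omega_{\varphi_t}$ with $\varphi_t\in\X$, and $\MA(\varphi_t)=\sigma_tdV$. Up to a function of $t$, the flow \eqref{eq:krf} reads
\begin{equation}\label{eq:maflow}
\frac{\partial\varphi_t}{\partial t}=\log\sigma_t-\beta\varphi_t+f.
\end{equation}
We have $\partial_t\sigma=\sigma\Delta_{\omega(t)}\dot\varphi=\dv(\sigma\nabla^{\omega(t)}\dot\varphi)$. Hence $\sigma$ solves \eqref{eq:mf} with $\eta=\omega_\varphi$ and $v=\beta\varphi-f$, which is the formal case $\epsilon=0$. We denote by $|\cdot|_s$ the norm of the Sobolev space $H^s=W^{s,2}$.

\begin{prop}\label{prop:eps}
Fix $T>0$ and an integer $s>n+3$. For $\epsilon$ sufficiently small, the equation \eqref{eq:mf} for the rule $\G_\epsilon$ has a classical solution $(\sigma^\epsilon_t,\varphi^\epsilon_t)$ on $[0,T]$ with initial value $\sigma_0$. It satisfies
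\[
|\sigma^\epsilon_t-\sigma_t|_s+|\varphi^\epsilon_t-\varphi_t|_{s+2}+|\G_\epsilon(\varphi^\epsilon_t)-\omega(t)|_s\le C\epsilon.
\]
\end{prop}

\begin{proof}
By the implicit function theorem and compactness there is an $r>0$ with the following property. The map $\rho\mapsto\varphi[\rho\,dV]\in H^{s+2}$ is uniformly Lipschitz on the probability densities with $|\rho-\sigma_t|_s\le r$, $t\in[0,T]$. The operators $Q_\epsilon$ are uniformly bounded on $H^{s+2}$, and $|Q_\epsilon\varphi_t-\varphi_t|_{s+2}\le C\epsilon$. After decreasing $r$, the factor $c$ in \eqref{eq:Geps} therefore equals $1$ on these balls, for all small $\epsilon$. There the equation takes the form
\[
\partial_t\rho=\dv\big(A_\epsilon[\rho]\,d\rho-B_\epsilon[\rho]\big),
\]
where $A_\epsilon[\rho]$ is the inverse of the metric $\omega+dd^cQ_\epsilon\varphi$ and $B_\epsilon[\rho]=\rho A_\epsilon[\rho]dv$. Since $H^s$ is an algebra, $A_\epsilon$ and $B_\epsilon$ are Lipschitz maps into $H^s$, and $A_\epsilon$ is positive, uniformly in $\epsilon$. The curve $\sigma$ solves this equation up to a term $\dv e_\epsilon$ with $|e_\epsilon|_s\le C\epsilon$. So $\rho=\sigma+w$ is a solution if and only if
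\[
\partial_tw-\dv(A_\epsilon[\sigma]dw)=\dv\mathcal N(w),\qquad w(0)=0,
\]
where
\[
\mathcal N(w):=(A_\epsilon[\sigma+w]-A_\epsilon[\sigma])(d\sigma+dw)-(B_\epsilon[\sigma+w]-B_\epsilon[\sigma])-e_\epsilon.
\]

On continuous curves $w$ of functions with mean zero, consider the norm
\[
\|w\|_\lambda^2:=\sup_te^{-2\lambda t}|w|_s^2+\int_0^Te^{-2\lambda t}\big(\lambda|w|_s^2+|w|_{s+1}^2\big)dt.
\]
The coefficients $A_\epsilon[\sigma]$ are smooth, uniformly in $\epsilon$. Hence the usual energy estimate applies to the solution $w'$ of the linear equation with right-hand side $\dv\mathcal N$. It gives
\[
\|w'\|_\lambda^2\le C\int_0^Te^{-2\lambda t}|\mathcal N|_s^2dt
\]
for all large $\lambda$, with $C$ independent of $\lambda$ and $\epsilon$. Moreover,
\[
|\mathcal N(w_1)-\mathcal N(w_2)|_s\le C(1+|w_1|_{s+1})|w_1-w_2|_s+C|w_2|_s|w_1-w_2|_{s+1}.
\]
On the ball $\|w\|_\lambda\le r'$ the map $w\mapsto w'$ therefore has Lipschitz constant at most $C(\lambda^{-1/2}+e^{\lambda T}r')$. Choose first $\lambda$ and then $r'\le re^{-\lambda T}$ so that this constant is at most $1/2$. The image of $0$ has norm $O(\epsilon)$. So for small $\epsilon$ there is a fixed point, of norm $O(\epsilon)$. The stated estimates follow, and the solution is classical because $H^s\subset C^3$.
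\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:mf} to the solution in Proposition \ref{prop:eps}. As $k\to\infty$ we get, in probability,
\[
\delta_N(t)\to\sigma^\epsilon_tdV,\qquad\frac1k[D_1(t)]\to\omega+dd^c\varphi^\epsilon_t,\qquad\omega_1(t)\to\G_\epsilon(\varphi^\epsilon_t).
\]
The first convergence is uniform in $t$, and the last one holds in $C^\infty$. By Proposition \ref{prop:unique} these limits do not depend on $s$. Now let $\epsilon\to0$, using Proposition \ref{prop:eps} for every $s$.
\end{proof}

\subsection{The zero-temperature limit}

Fix a smooth function $F$ and take $f=\beta F$. Set
\[
F_t:=e^{-t}\varphi_0+(1-e^{-t})F,\qquad X(t):=\{P(F_t)=F_t\},
\]
where $P(F_t)$ is the largest $\omega$-psh function below $F_t$.

\begin{cor}\label{cor:zero}
For each $t\ge0$, in the weak topology,
\[
\lim_{\beta\to\infty}\lim_{\epsilon\to0}\lim_{k\to\infty}\delta_N(t/\beta)=\frac1V\,1_{X(t)}(\omega+dd^cF_t)^n.
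\]
\end{cor}

\begin{proof}
After the time change, \eqref{eq:maflow} becomes $\dot\varphi=\beta^{-1}\log\sigma-\varphi+F$. By \cite[Section 3.1]{bl} its solution converges uniformly to $P(F_t)$ as $\beta\to\infty$. Hence the Monge-Amp\`ere measures converge weakly to $\MA(P(F_t))$. This is the measure in the statement \cite[Section 2.3]{bl}.
\end{proof}

\section{Application to the Wasserstein gradient flow of the K-energy}\label{sec:wass}

In this section $\beta>0$, $\G\equiv\omega$ and $v=\beta\varphi-f$, so that \eqref{eq:mf} is the equation \eqref{eq:wass}. For large $s$ the map $\rho\mapsto\rho\nabla v$ is locally Lipschitz on the positive probability densities in $H^s$. By Duhamel's formula there is thus a smooth solution on a maximal interval $[0,T[$. It can be continued as long as $\log\rho$ stays bounded in every $C^j$. We assume that $T<\infty$ and establish such bounds.

\subsection{A priori estimates}

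\subsubsection{The upper bound on $\rho$}

By the arithmetic-geometric mean inequality, $\Delta\varphi\ge n(\rho^{1/n}-1)$. At a spatial maximum of $\rho$ we therefore have
\[
\partial_t\rho\le-\rho\Delta v\le\rho\,(C-\beta n\rho^{1/n}).
\]
Hence $\rho\le C$, and by (P2) $\varphi$ is bounded in a H\"older space. These two bounds do not depend on $T$.

\subsubsection{The negative moments of $\rho$}

For $p>0$ and $q:=\rho^{-p/2}$ the equation gives
\[
\frac{d}{dt}\int q^2\le-c_p\int|\nabla q|^2+C_p\int q^2|\nabla v|^2.
\]
Write $\varphi=Q_\delta\varphi+u$. By the H\"older bound, $\|u\|_\infty\to0$ with $\delta$, uniformly in time. Moreover, $\Delta u\ge-C_\delta$. For small $\delta$, Lemma \ref{lem:form} thus bounds the right-hand side by $C\int q^2$. Hence
\begin{equation}\label{eq:neg}
\sup_{t<T}\int\rho^{-p}<\infty\quad\text{for all }p.
\end{equation}

\subsubsection{The gradient bound on $\varphi$}

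\begin{lem}\label{lem:grad}
Set $\kappa:=n/(n+2)$. For $p\ge6$ and $t<T$,
\[
\|\rho\nabla v\|_p^p\le C_p\big(1+\|\nabla\rho\|_p^{\kappa p}\big).
\]
\end{lem}

\begin{proof}
The pointwise computation follows \cite{blo,ch}. Set $B:=|\nabla\varphi|^2$ and $\Delta':=\Delta_{\omega_\varphi}$. Use normal coordinates for $\omega$ in which $\omega_\varphi$ is diagonal, with eigenvalues $\lambda_i$. Differentiating the Monge-Amp\`ere equation gives
\[
\Delta'B\ge-2|\nabla\log\rho|B^{1/2}+\sum_{i,j}\frac{|\varphi_{ij}|^2}{\lambda_i}-KB\sum_i\frac1{\lambda_i},
\]
where $K\geq 0$ only depends on the curvature of $\omega$. Let
\[
A:=(K+1+M)\varphi-\varphi^2/2,\qquad M:=\sup_{X\times[0,T[}|\varphi|.
\]
As a function of $\varphi$ it satisfies $A'\ge K+1$ and $A''=-1$. We have
\[
e^A\Delta'(e^{-A}B)=\Delta'B-2A'\,\mathrm{Re}\sum_i\frac{\varphi_{\bar i}B_i}{\lambda_i}+(A'^2+1)B\sum_i\frac{|\varphi_i|^2}{\lambda_i}-A'B\Delta'\varphi.
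\]
Insert $B_i=\sum_j\varphi_{ij}\varphi_{\bar j}+(\lambda_i-1)\varphi_i$ and $\Delta'\varphi=n-\sum\lambda_i^{-1}$. Discarding the square $\sum\lambda_i^{-1}|\varphi_{ij}-A'\varphi_i\varphi_j|^2$, we get
\[
e^A\Delta'(e^{-A}B)\ge B\sum_i\frac{1+|\varphi_i|^2}{\lambda_i}-CB-2|\nabla\log\rho|B^{1/2}.
\]
The sum is at least $n(B/\rho)^{1/n}\ge cB^{1/n}$.

Next, $\int(e^{-A}B)^m\Delta'(e^{-A}B)\rho\le0$ for any $m\ge1$. Choosing $m$ so that $p=2m+2+2/n$ gives
\[
\int|\nabla\varphi|^p\rho\le C\int\big(|\nabla\varphi|^{p-2/n}+|\nabla\varphi|^{p-1-2/n}|\nabla\log\rho|\big)\rho.
\]
By Young's inequality,
\[
\int|\nabla\varphi|^p\rho\le C+C\int|\nabla\log\rho|^{\kappa p}\rho.
\]
By H\"older's inequality and \eqref{eq:neg}, the last integral is at most $C\|\nabla\rho\|_p^{\kappa p}$. Since $\rho$ is bounded, this proves the lemma.
\end{proof}

\subsubsection{The gradient bound on $\rho$}

The $L^p$-estimate for the heat equation gives, for $T'<T$,
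\[
\int_0^{T'}\|\nabla\rho\|_p^p\,dt\le C+C\int_0^{T'}\|\rho\nabla v\|_p^p\,dt,
\]
with $C$ independent of $T'$. Since $\kappa<1$, Lemma \ref{lem:grad} shows that $\nabla\rho$ and $W:=\rho\nabla v$ belong to $L^p(X\times[0,T[)$ for all $p$.

To get a bound at each time we use that $\|\Delta\varphi\|_1\le2n$ and $\|\nabla\varphi\|_2\le C$. These give $\|\dv W\|_1\le C(1+\|\nabla\rho\|_2)$. For $0<\tau\le T$ we also have
\[
\|\nabla Q_\tau\dv W\|_1\le C\tau^{-1/2}\|\dv W\|_1,\qquad\|\nabla Q_\tau\dv W\|_{2p}\le C\tau^{-1}\|W\|_{2p}.
\]
By H\"older's inequality,
\[
\|\nabla Q_\tau\dv W_s\|_p\le\tau^{-1+\gamma}a(s),\qquad\gamma:=\frac1{4p-2},
\]
where $a\in L^m(0,T)$ for all $m$. Duhamel's formula
\[
\rho_t=Q_t\rho_0-\int_0^tQ_{t-s}\dv W_s\,ds
\]
now shows that $\rho_t$ is bounded in $W^{1,p}$ for all $p$, uniformly in $t<T$. By \eqref{eq:neg} the same is true of $\log\rho_t$.

\subsubsection{Higher order estimates}

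By \cite{ch}, a bound on $\|\log\rho\|_{W^{1,p}}$ for some $p>2n$ implies a bound on $\Delta\varphi$. Since $\log\rho$ is also bounded in a H\"older space, \cite{wa} then bounds $\varphi$ in $C^{2,\alpha}$ for some $\alpha>0$. (For $n=1$ both statements are linear.) If $\rho$ and $\nabla\varphi$ are bounded in $C^{j,\alpha}$, Duhamel's formula bounds $\rho$ in $C^{j+1,\alpha'}$ for $\alpha'<\alpha$. The Schauder estimates then bound $\varphi$ in $C^{j+3,\alpha'}$. By induction $\log\rho$ is bounded in every $C^j$, which contradicts the maximality of $T$.

\subsection{Large time asymptotics and proof of Theorem \ref{thm:wass}}

We have shown that the solution is global, so the last statement of the theorem follows from Theorem \ref{thm:mf}. It remains to study the limit $t\to\infty$. Following \cite{b4} we write the K-energy as a free energy,
\[
\mathcal F(\mu):=\beta E(\mu)+\int f\,d\mu+\Ent(\mu).
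\]
By the theorem of Aubin and Yau there is a $\varphi_*\in\cH$ with $\mu_*:=\MA(\varphi_*)=e^{\beta\varphi_*-f}dV$. Testing $E(\mu)$ on $\varphi_*$ gives
\[
\mathcal F(\mu)-\mathcal F(\mu_*)\ge\Ent(\mu|\mu_*).
\]

Set $\mu=\rho_tdV$ and $Z=\int e^v$. Since $v$ is bounded uniformly in time, the measures $e^vdV/Z$ satisfy a uniform logarithmic Sobolev inequality \cite{hs}. Hence
\[
\frac{d}{dt}\mathcal F(\mu)=-\int|\nabla(\log\rho-v)|^2d\mu\le-c\,\Ent(\mu\,|\,e^vdV/Z).
\]
The entropy on the right equals $\mathcal F(\mu)-\beta\cE(\varphi)+\log Z$. We also have
\[
\log Z\ge\int v\,d\mu_*-\Ent(\mu_*),\qquad\cE(\varphi)\le E(\mu_*)+\int\varphi\,d\mu_*.
\]
So this entropy is at least $\mathcal F(\mu)-\mathcal F(\mu_*)$. It follows that $\mathcal F(\mu)-\mathcal F(\mu_*)$ decays exponentially, and hence so does $\Ent(\mu|\mu_*)$. This completes the proof. \qed

\section{Further questions (an outlook)}

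Three restrictions in Theorem \ref{thm:main} come from the method.

First, the proof of Theorem \ref{thm:mf} uses compactness, so it does not say how fast $\epsilon$ may decrease with $k$. It is natural to ask whether any $\epsilon\gg1/k$ is allowed, since $k^{-1/2}$ is the typical distance between neighboring particles.

Second, for $\beta<0$ the drift has been smoothed, because the estimate \eqref{eq:LPsi} uses that the interaction is repulsive.

Third, the K\"ahler class is kept fixed. For a moving class the dimension of the linear system changes with time, so a microscopic model would have to create and remove particles.

\end{document}
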